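\documentclass{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}

\DeclareMathOperator{\Area}{Area}
\newcommand{\eps}{\varepsilon}
\newcommand{\hX}{\widehat X}
\newcommand{\tX}{\widetilde X}
\newcommand{\tA}{\widetilde A}

\title{Local Quasiconvexity from Negative Irreducible Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wilton's conjecture that a finite 2-complex of negative irreducible curvature has a hyperbolic, locally quasiconvex fundamental group. We deduce that a random group with at least two more generators than relators is locally quasiconvex.
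\end{abstract}

\section{Introduction}\label{sec:intro}

A hyperbolic group is \emph{locally quasiconvex} if all of its finitely generated subgroups are quasiconvex. Free groups and surface groups are the classical examples. McCammond--Wise \cite{MW} found many more among small cancellation groups. Wise \cite{WiseSec} proved local quasiconvexity for nonpositively curved piecewise Euclidean 2-complexes of negative sectional curvature. Linton showed that one-relator groups with negative immersions are hyperbolic \cite{Linton1}, and later characterized the locally quasiconvex groups among one-relator and free-by-cyclic groups \cite{Linton2}.

The basic two-dimensional non-example is a hyperbolic group $F_n\rtimes\mathbb Z$, whose Euler characteristic is zero. Wise \cite{WiseNPI} conjectured that a uniformly negative Euler characteristic for the complexes immersed in $X$ forces $\pi_1X$ to be hyperbolic and locally quasiconvex. Wilton \cite{WiltonSurvey,WiltonRat} measured this negativity by a computable rational number, the \emph{maximal irreducible curvature} $\rho_+(X)$. It is the largest Euler characteristic per unit area of an irreducible branched complex that maps essentially to $X$ (Definition~\ref{def:rho}). He conjectured the following statement in \cite{WiltonSurvey}.

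\begin{theorem}\label{thm:main}
Let $X$ be a finite connected 2-complex with $\rho_+(X)<0$. Then $\pi_1X$ is hyperbolic and locally quasiconvex.
\end{theorem}

These groups were known to be coherent \cite{LW,WiltonSurvey}, and the one-relator case follows from Linton's work. To our knowledge, neither conclusion was known in general. Wise's formulation assumes negativity only for unbranched immersions. Our proof needs branched ones, so we do not settle that version.

Both conclusions come from a single estimate, which is uniform over all subgroups. Write $|A|$ for the number of vertices plus the number of edges of a graph $A$. A connected subgraph of a complex is a \emph{carrier} if its inclusion is $\pi_1$-surjective.

\begin{theorem}\label{thm:log}
Let $X$ be a finite connected 2-complex with $\rho_+(X)<0$. There exists $Q$ with the following property. Let $A$ be a finite carrier in a connected cover of $X$, and let $\tA$ be its preimage in the universal cover $\tX$. Then every geodesic of $\tX^1$ between vertices of $\tA$ has all of its vertices within distance $Q\log(1+|A|)$ of $\tA$.
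\end{theorem}

Large circles in the universal cover of a closed hyperbolic surface show that the logarithm is needed.

Our use of minimal cores parallels that of Kohav--Lazarovich \cite{KL}. They attach to a subgroup a core of least size, use minimality to rule out folds, and draw uniform constants from the finiteness of the local configurations. Their cores are graphs, and their subgroups are assumed to be quasiconvex. Here the cores are 2-complexes, and quasiconvexity is the conclusion. We use Stallings' folds \cite{Stallings}, and the unfolding and linear programming methods of Louder--Wilton \cite{LW} and Wilton \cite{WiltonPairs,WiltonRat}.

Theorem~\ref{thm:main} removes the metric hypothesis from Wise's theorem on sectional curvature (Corollary~\ref{cor:sec}). It also applies to most presentations of negative Euler characteristic:

\begin{theorem}\label{thm:random}
Let $1\le k\le m-2$, and let $r_1,\dots,r_k$ be independent uniformly random cyclically reduced words of length $\ell$ in $x_1,\dots,x_m$. With probability tending to $1$ as $\ell\to\infty$, the group $\langle x_1,\dots,x_m\mid r_1,\dots,r_k\rangle$ is locally quasiconvex.
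\end{theorem}

Arzhantseva \cite{Arz} proved quasiconvexity for subgroups whose rank is bounded before $\ell$ tends to infinity. In the range of Theorem~\ref{thm:random}, Kielak--Kropholler--Wilkes \cite{KKW} proved coherence, and the case $k=1$ can be deduced from \cite{Linton2}. By \cite[Theorem 1.1]{KL}, ascending chains of free quasiconvex subgroups of constant rank stabilize in any hyperbolic group. For the groups in Theorems~\ref{thm:main} and~\ref{thm:random}, this now holds for all chains of free subgroups of constant finite rank. Compare Kapovich \cite{Kap}, where the rank is fixed in advance.

\section{Outline}\label{sec:outline}

We begin with the count that underlies the coherence theorems of Wise and Louder--Wilton, and explain what must be added to it. The terms are defined in \S\ref{sec:prelim}.

\begin{observation}[\cite{WiseSec,LW}]
Suppose $\rho_+(X)\le-\eps<0$. Let $Y$ be an unbranched, irreducible, essential complex over $X$, with $\pi_1Y$ generated by $r$ elements. Then $Y$ has at most $(r-1)/\eps$ faces.
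\end{observation}
\begin{proof}
We have $1-r\le\chi(Y)\le-\eps\Area(Y)$.
\end{proof}

To apply this to a subgroup, one collapses and discards parts of a complex until it is irreducible. Any geodesic drawn in the complex is lost on the way. We therefore require our cores to contain a prescribed graph $A\cup B$, where $A$ carries the subgroup and $B$ is a path under investigation. In \S\ref{sec:unfolding} we show that a minimal core unfolds to a complex whose links are irreducible away from $A\cup B$.

The curvature hypothesis does not apply to a complex with even one bad link. In \S\ref{sec:local}--\S\ref{sec:gluing} we show that it does apply after allowing a bounded error for each bad link. The reason is that irreducibility and essentiality can both be certified by finitely many local types, so that linear programming duality is available.

In \S\ref{sec:counting} we deduce that a minimal core has $O(|B|)$ faces far from $A$. We use this twice. When $B$ is an essential loop, it shows that the injectivity radius of the cover grows linearly with the distance from $A$. In \S\ref{sec:qc} we take $B$ to contain a piece of a geodesic that reaches distance $D$ from $A$. The core then has $O(D)$ distant faces, while the large injectivity radius forces it to have at least a multiple of $D^2$. This proves Theorems~\ref{thm:log} and~\ref{thm:main}. The applications are in \S\ref{sec:examples}.

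\section{Preliminaries}\label{sec:prelim}

\begin{notation}
An oriented edge $e$ runs from $o(e)$ to $t(e)$ and has reverse $\bar e$. Maps of graphs send edges to edges. Throughout, $X$ is a finite connected 2-complex whose faces are attached by an immersion $S_X\to X^1$, where $S_X$ is a disjoint union of subdivided circles. The edges of $S_X$ are called \emph{sides} and its vertices \emph{corners}. We fix an integer $L\ge1$ that bounds the lengths of these circles. Distances in covers of $X$ are measured in the 1-skeleton.
\end{notation}

\begin{definition}
A \emph{complex over $X$}, denoted by $Y$, consists of a finite graph $Y^1$, a finite union of circles $S_Y$, maps $S_Y\to Y^1\to X^1$, and an immersion $S_Y\to S_X$, such that the two maps $S_Y\to X^1$ agree. Each circle of $S_Y$ covers a circle of $S_X$, and $\Area(Y)$ is the sum of the degrees. If all degrees are $1$ then $Y$ is \emph{unbranched}. In this case we regard it as an ordinary 2-complex with a combinatorial map to $X$.

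The \emph{link} of a vertex $y$ of $Y$ has a vertex for each oriented edge starting at $y$, and an edge for each corner at $y$. It has no loops, since $S_Y\to Y^1$ is an immersion.
\end{definition}

\begin{definition}[\cite{WiltonSurvey,WiltonRat}]\label{def:rho}
A link is \emph{irreducible} if it is nonempty and connected, and has no cut vertex and no vertex of valence less than $2$. Let $Y$ be a connected complex over $X$. Let $Y^1\to\overline Y^1\to X^1$ be the factorization into Stallings' folds followed by an immersion.
\begin{enumerate}
\item $Y$ is \emph{irreducible} if all of its links are.
\item $Y$ is \emph{essential} if $Y^1\to X^1$ is $\pi_1$-injective, and no two sides of $Y$ lie over both the same edge of $\overline Y^1$ and the same side of $X$.
\end{enumerate}
We set
\[
\rho_+(X)=\sup_Y\frac{\chi(Y^1)+\Area(Y)}{\Area(Y)},
\]
where $Y$ ranges over the irreducible essential complexes over $X$, and $\sup\emptyset=-\infty$.
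\end{definition}

\begin{remark}
Wilton calls such complexes \emph{visibly} irreducible, and also admits the complexes that unfold to them. This does not change the supremum.
\end{remark}

Until the end of \S\ref{sec:qc} we fix $\eps>0$ with $\rho_+(X)\le-\eps$. Thus every irreducible essential $Y$ satisfies
\begin{equation}\label{eq:hyp}
\chi(Y^1)+(1+\eps)\Area(Y)\le0.
\end{equation}
All constants depend only on $X$ and $\eps$.

\begin{setup}\label{setup}
$\hX$ is a connected cover of $X$, and $A\subset\hX$ is a finite carrier. $B\subset\hX$ is a finite connected subgraph that either meets $A$ or contains a closed path that is not null-homotopic in $\hX$. We denote by $A^+$ the component of $A\cup B$ containing $A$. Finally, $\gamma$ is a closed path in $A^+$, possibly constant, that is null-homotopic in $\hX$.
\end{setup}

\begin{definition}
In Setup~\ref{setup}, a \emph{core} is a finite connected 2-complex $Z\supset A\cup B$, with a combinatorial map $Z\to\hX$ extending the inclusion of $A\cup B$, such that:
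\begin{enumerate}
\item $\pi_1A^+\to\pi_1Z$ is surjective, and
\item $\gamma$ is null-homotopic in $Z$.
\end{enumerate}
A core is \emph{minimal} if it has the least number of faces and, subject to that, the least number of edges.
\end{definition}

\begin{lemma}
Cores exist. Hence so do minimal cores.
\end{lemma}
\begin{proof}
Let $Z_0\subset\hX$ be a finite connected graph containing $A\cup B$, based in $A$. Choose generators $g_i$ of $\pi_1Z_0$, and loops $h_i$ in $A$ that are homotopic to them in $\hX$. In $\pi_1\hX^1$, write each $g_ih_i^{-1}$, and a based conjugate of $\gamma$, as a product of conjugates of boundaries of faces. For each factor, attach to the basepoint of $Z_0$ an arc with a disc at its end, mapped to the conjugating path and the face. This does not change the fundamental group.

Now fold until the 1-skeleton immerses in $\hX^1$, and call the result $Z$. Folds are $\pi_1$-surjective. Since $\pi_1Z^1\to\pi_1\hX^1$ is injective, the chosen product expressions hold in $\pi_1Z^1$. Therefore $g_i=h_i$ and $\gamma=1$ in $\pi_1Z$.
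\end{proof}

\section{Unfolding cores}\label{sec:unfolding}

In this section $Z$ is a minimal core in Setup~\ref{setup}. Our aim is the following relative form of the unfolding argument of \cite{LW}, which goes back to Whitehead's cut vertex lemma.

\begin{proposition}\label{prop:unfold}
There exist a core $Y$ and a combinatorial map $q:Y\to Z$ over $\hX$, equal to the identity on $A\cup B$, such that:
\begin{enumerate}
\item $q$ is a bijection on faces and a homotopy equivalence on 1-skeleta.
\item $Y$ is the union of $A\cup B$ and its closed faces.
\item Every vertex of $Y$ outside $A\cup B$ has an irreducible link.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:split}
Suppose that a core $Y$ is obtained from a complex $Y'\supset A\cup B$ by identifying two vertices or by attaching an edge. Then $Y'$ has two components, and the one containing $A$ is a core.
\end{lemma}
\begin{proof}
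If $Y'$ were connected, then $\pi_1A^+$ would map into the first factor of $\pi_1Y=\pi_1Y'*\mathbb Z$, and would not surject. So $Y'=Y_1\sqcup Y_2$ with $A^+\subset Y_1$, and $\pi_1Y=\pi_1Y_1*\pi_1Y_2$. Surjectivity gives $\pi_1Y_2=1$. By the assumption on $B$, it cannot lie in $Y_2$. Thus $Y_1$ contains $A\cup B$, and $\pi_1Y_1\to\pi_1Y$ is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:minimal}
The map $Z^1\to X^1$ is an immersion. No two sides of $Z$ lie over both the same edge of $Z^1$ and the same side of $X$. Moreover, $Z$ is the union of $A\cup B$ and its closed faces.
\end{lemma}
\begin{proof}
If $Z^1\to\hX^1$ were not an immersion, a fold would give a core with the same faces and fewer edges. This proves the first assertion. Two sides as in the second assertion would belong to distinct faces. These faces would have the same attaching map, by uniqueness of lifts through an immersion, so one of them could be deleted. Finally, if an edge lay neither in $A\cup B$ nor in a face, then removing it and applying Lemma~\ref{lem:split} would give a smaller core.
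\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unfold}]
Consider all $q:Y\to Z$ as in the statement that satisfy (1) and (2). The identity is one, by Lemma~\ref{lem:minimal}. The number of vertices of $Y$ is at most $|A\cup B|+L\Area(Z)$, so we may choose $Y$ to maximize it. Let $y\notin A\cup B$ be a vertex. By (2), its link is nonempty and has no isolated vertices. We exclude the three remaining ways in which it could fail to be irreducible.

\textbf{Case 1. The link is disconnected.} Split $y$ into two vertices by dividing the components of the link between them. By Lemma~\ref{lem:split} the result has two components, one of which is a core. The other contains one of the new vertices, and hence a face. This contradicts the minimality of $Z$.

\textbf{Case 2. The link has a vertex of valence $1$.} The corresponding edge carries exactly one side, and is not in $A\cup B$. Collapsing the face through this edge gives a core with fewer faces, which is again a contradiction.

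\textbf{Case 3. The link is connected and has a cut vertex $e$.} Write the link as $\Lambda_1\cup\Lambda_2$, where $\Lambda_1\cap\Lambda_2=\{e\}$ and $e$ has positive valence in both. Replace $y$ by vertices $y_1,y_2$, and give $y_i$ the corners of $\Lambda_i$ and the edge germs of $\Lambda_i-\{e\}$. Replace $e$ by edges $e_i$ from $y_i$ to $t(e)$. If $e$ is a loop, $t(e)$ means the vertex that received the germ $\bar e$. A side over $e$ is assigned to $e_i$ if its corner at the initial end of $e$ lies in $\Lambda_i$.

Folding $e_1$ with $e_2$ recovers $Y$. Since $y_1\ne y_2$, this fold is a homotopy equivalence on 1-skeleta, and so induces an isomorphism between the fundamental groups of the 2-complexes. The graph $A\cup B$ is untouched. We have obtained a core satisfying (1) and (2) with one more vertex, contrary to the choice of $Y$.
\end{proof}

\section{Certifying injectivity}\label{sec:local}

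We need to recognize $\pi_1$-injective maps of graphs from local data. Wilton does this with his origamis \cite{WiltonRat}. We use a variant that is quick to verify.

Let $q:Y^1\to\Gamma$ be a map of finite graphs. Write $Y_v$ for the set of vertices over a vertex $v$, and $Y_e$ for the set of oriented edges over an oriented edge $e$. Suppose that each $Y_e$ is given an equivalence relation $\sim_e$. Define a graph $F_v$ with vertex set
\[
Y_v\ \sqcup\bigsqcup_{o(e)=v}Y_e/{\sim_e}.
\]
For each $e$ starting at $v$ and each $a\in Y_e$, it has an edge joining $o(a)$ to the class of $a$.

\begin{definition}
The relations $\sim_e$ form a \emph{certificate} if for every vertex $v$:
\begin{enumerate}
\item[(C1)] $F_v$ is a forest.
\item[(C2)] If $o(e)=v$, $a,b\in Y_e$, and $o(a),o(b)$ are joined in $F_v$ by a possibly constant path using no edge from $Y_e$, then $\bar a\sim_{\bar e}\bar b$.
\end{enumerate}
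\end{definition}

\begin{lemma}\label{lem:cert}
The map $q$ is $\pi_1$-injective on each component if and only if it has a certificate.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is connected. Let $T$ be its universal cover.

Suppose $q$ is $\pi_1$-injective on each component. Then the pullback $F=Y^1\times_\Gamma T$ is a forest. Lift $e$ to $T$, and identify $Y_e$ with the edges of $F$ over the lift. Consider the part of $F$ over the half-tree into which the lift points. Declare $a\sim_eb$ if $t(a)$ and $t(b)$ lie in the same component of this part. The relation does not depend on the lift. The graph $F_v$ is obtained from $F$ by collapsing disjoint subtrees and discarding some isolated points, which gives (C1). A path as in (C2) yields a path in $F$ over the half-tree into which $\bar e$ points, which gives (C2).

Conversely, suppose a certificate is given. An \emph{excursion over $e$} is a reduced path $a\,p\,\bar b$ in $Y^1$, with $a,b\in Y_e$, whose image lifts to a closed path in $T$ that visits its initial vertex only at its two ends. We claim that then $a\ne b$ and $a\sim_eb$, and we argue by induction on length.

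Let $v=t(e)$. If $p$ is constant, then $a\neq b$ because the path is reduced, and $a\sim_eb$ by (C2) applied to $\bar e$. Otherwise $p$ is a concatenation of shorter excursions $a_ip_i\bar b_i$, over edges that start at $v$ and differ from $\bar e$. By induction, each gives a reduced path of length two in $F_v$ from $o(a_i)$ to $o(b_i)$. Since $p$ is reduced, $b_i\ne a_{i+1}$. We thus get a nonconstant reduced path in $F_v$ from $t(a)$ to $t(b)$ that avoids $Y_{\bar e}$. By (C1), $t(a)\ne t(b)$, so $a\neq b$. By (C2), $a\sim_eb$. This proves the claim.

A nonconstant reduced closed path in $Y^1$ with null-homotopic image is a concatenation of excursions. As above, it gives a nonconstant reduced closed path in some $F_v$, which contradicts (C1).
\end{proof}

\section{Gluing local types}\label{sec:gluing}

We now extend \eqref{eq:hyp} to complexes in which some links are not irreducible.

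\begin{definition}
An \emph{admissible pair} $(Y,\Gamma)$ is a possibly disconnected complex $Y$ over $X$, with a factorization $Y^1\to\Gamma\to X^1$, such that:
\begin{enumerate}
\item $S_Y\to Y^1$ and $Y^1\to\Gamma$ are surjective, and $\Gamma\to X^1$ is an immersion.
\item $Y^1\to\Gamma$ is $\pi_1$-injective on each component.
\item No two sides of $Y$ lie over both the same edge of $\Gamma$ and the same side of $X$.
\end{enumerate}
A vertex $v$ of $\Gamma$ is \emph{regular} if every vertex in $Y_v$ has an irreducible link, and \emph{singular} otherwise.
\end{definition}

\begin{proposition}\label{prop:error}
There exists $C\geq0$ such that every admissible pair with $s$ singular vertices satisfies
\[
\chi(Y^1)+(1+\eps)\Area(Y)\le Cs.
\]
\end{proposition}

\begin{proof}
The first two steps set up a linear system in the manner of \cite{LW,WiltonRat}. The third passes to its dual.

\textbf{Step 1. Types.} Equip an admissible pair with a certificate. By (3), the sides of $Y$ over an edge of $\Gamma$ are identified with a set of sides of $X$. Likewise, the corners of $Y$ over a vertex of $\Gamma$ are identified with a set of corners of $X$. Indeed, since $\Gamma$ is immersed, two corners with the same images in $\Gamma$ and $S_X$ would be followed by two sides violating (3).

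The \emph{type} of an oriented edge $e$ of $\Gamma$ records its image in $X^1$, the set of sides over it, the partition of this set given by $Y_e$, and the relations $\sim_e$ and $\sim_{\bar e}$. A type $\eta$ determines the type $\bar\eta\neq\eta$ of the reversed edge. The \emph{type} of a vertex $v$ records its image in $X^1$, the types of the edges starting at $v$, the set of corners over $v$, and the partition of this set given by $Y_v$.

There are finitely many types. By (1), each vertex and edge of $Y$ is a nonempty block in one of these partitions, and their incidences can be read off from $S_X$. So the type of $v$ determines the links of the vertices in $Y_v$, the graph $F_v$, and the validity of (C1) and (C2) at $v$.

Let $V$ be the real vector space generated by the edge types, with relations $\bar\eta=-\eta$. For a vertex $v$ of type $\tau$, set
\begin{align*}
\partial\tau&=\sum_{o(e)=v}\operatorname{type}(e)\in V,\\
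\varphi(\tau)&=\#Y_v-\frac12\sum_{o(e)=v}\#Y_e+(1+\eps)\sum_c\frac1{\ell(c)}.
\end{align*}
Here $c$ ranges over the corners over $v$, and $\ell(c)$ is the length of the circle of $S_X$ containing $c$. Summing over the vertices of $\Gamma$, with types $\tau_v$, gives
\begin{equation}\label{eq:sums}
\sum_v\partial\tau_v=0,\qquad\sum_v\varphi(\tau_v)=\chi(Y^1)+(1+\eps)\Area(Y).
\end{equation}

\textbf{Step 2. Gluing.} Let $\mathcal R$ be the set of all types of regular vertices of admissible pairs. We claim that for nonnegative real numbers $(x_\tau)_{\tau\in\mathcal R}$,
\begin{equation}\label{eq:cone}
\sum x_\tau\,\partial\tau=0\quad\Longrightarrow\quad\sum x_\tau\,\varphi(\tau)\le0.
\end{equation}
The cone of solutions is rational, so we may assume that the $x_\tau$ are integers.

Take $x_\tau$ vertices of type $\tau$, together with their edge germs. There are equally many germs of types $\eta$ and $\bar\eta$. Pair them off to obtain a finite graph $\Gamma$ immersed in $X^1$. Over paired germs, the sides and their partitions agree, so the local pictures glue to a graph $Y^1$ and a graph $S_Y$. Every corner meets exactly two ends of sides, corresponding to the two that it meets in $S_X$. Hence $S_Y$ is a union of circles immersed in $S_X$, and $Y$ is a complex over $X$, possibly branched.

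All links of $Y$ are irreducible, and condition (3) holds by construction. The relations recorded in the types form a certificate, so $Y^1\to\Gamma$ is $\pi_1$-injective on components by Lemma~\ref{lem:cert}. Since $\Gamma$ is immersed, the map from each component of $Y^1$ to $\Gamma$ factors through its folded graph. It follows that each component of $Y$ is essential. Now \eqref{eq:hyp} and \eqref{eq:sums} give \eqref{eq:cone}.

\textbf{Step 3. Duality.} By Farkas' lemma, \eqref{eq:cone} implies that there is a linear functional $\lambda$ on $V$ with $\varphi(\tau)\le\lambda(\partial\tau)$ for all $\tau\in\mathcal R$. Let $C\ge0$ bound $\varphi(\tau)-\lambda(\partial\tau)$ over all vertex types. For any admissible pair, \eqref{eq:sums} gives
\[
\chi(Y^1)+(1+\eps)\Area(Y)=\sum_v\bigl(\varphi(\tau_v)-\lambda(\partial\tau_v)\bigr).
\]
Each regular vertex contributes at most $0$, and each singular vertex at most $C$.
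\end{proof}

\section{Counting faces}\label{sec:counting}

Let $Z$ be a minimal core in Setup~\ref{setup}. Denote by $n(t)$ the number of faces of $Z$ all of whose vertices map to points of $\hX$ at distance at least $t$ from $A$.

\begin{proposition}\label{prop:count}
There exists $K_1$ such that every minimal core satisfies
\[
n(t_A)\le K_1|B|,\qquad\text{where }t_A=K_1\log(1+|A|).
\]
\end{proposition}
\begin{proof}
Let $q:Y\to Z$ be given by Proposition~\ref{prop:unfold}. Let $P\subset Y$ be the union of the closed faces counted by $n(t)$. Let $P'$ be the union of $A\cup B$ and the other closed faces. Then $Y=P\cup P'$, and $P\cap P'$ is a graph. Denote by $u$ the number of edges of $P\cap P'$, and by $s$ the number of vertices of $q(P)\cap q(P')$.

Since $A^+\subset P'$, the map $H_1(P')\to H_1(Y)$ is onto. By the Mayer--Vietoris sequence, so is $H_1(P\cap P')\to H_1(P)$. Hence $\chi(P)\ge-b_1(P)\ge-u$.

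The pair $(P,q(P^1))$ is admissible, by Lemma~\ref{lem:minimal} and Proposition~\ref{prop:unfold}(1). A vertex of $P$ outside $P'$ has the same link in $P$ as in $Y$, and this link is irreducible. So the pair has at most $s$ singular vertices. Proposition~\ref{prop:error} reads $\chi(P)+\eps\,n(t)\le Cs$, and therefore
\begin{equation}\label{eq:frontier}
\eps\,n(t)\le Cs+u.
\end{equation}

Set $K=(C+1)L/\eps$. For $t=0$ we have $P'=A\cup B$, so \eqref{eq:frontier} gives $n(0)\le K(|A|+|B|)$.

Now let $t\ge L$. The image of $P$ in $\hX$ misses $A$. A face of $P'$ whose image meets that of $P$ is counted by $n(t-L)$ but not by $n(t)$. Thus both $s$ and $u$ are at most $|B|+L(n(t-L)-n(t))$, and
\[
n(t)\le K\bigl(|B|+n(t-L)-n(t)\bigr).
\]
With $\theta=K/(K+1)$, this says that $n(t)-K|B|\le\theta\,(n(t-L)-K|B|)$. By induction,
\[
n(jL)\le K|B|+\theta^jK|A|\qquad\text{for all }j\ge0.
\]
The last term is at most $1\le|B|$ once $j\ge\log(K|A|)/\log(1/\theta)$. Since $n$ is nonincreasing, any sufficiently large $K_1$ works.
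\end{proof}

\begin{lemma}\label{lem:inj}
There exists $K_2\ge1$ with the following property. Let $A$ be a finite carrier in a connected cover $\hX$. If a closed path of length $\ell$ through a vertex $v$ is not null-homotopic in $\hX$, then $d(v,A)\le t_A+K_2\ell$.
\end{lemma}
\begin{proof}
Let $B$ be the image of the path, so that $|B|\le2\ell$. Let $\gamma$ be constant, and let $Z$ be a minimal core. Since $Z$ is connected, every integer $i$ with $t_A+L<i\le d(v,A)$ is the distance from $A$ of the image of some vertex of $Z$. By Lemma~\ref{lem:minimal}, that vertex lies in $B$ or in a face counted by $n(t_A)$. Hence
\[
d(v,A)-t_A-L\le|B|+LK_1|B|,
\]
and we may take $K_2=L+2+2LK_1$.
\end{proof}

\section{Quasiconvex subgroups}\label{sec:qc}

We compare Proposition~\ref{prop:count} with a quadratic lower bound. The lower bound is of the kind used to deduce hyperbolicity from a subquadratic isoperimetric inequality \cite{Gromov}. It counts distinct faces rather than faces with multiplicity; compare \cite{KK}.

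\begin{proof}[Proof of Theorem~\ref{thm:log}]
Let $\hX$ be the given cover. The graph $\tA$ is connected, because $A$ is a carrier. Let $\sigma$ be a geodesic between vertices of $\tA$, and let $z$ be a vertex of $\sigma$ that maximizes $D=d(z,\tA)$. Set
\[
R=\frac D{5K_2},\qquad r=R-L.
\]
If $D<2t_A$ or $r\le0$, then $D$ satisfies a bound of the required form. We assume otherwise, and bound $D$ by a constant.

\textbf{Step 1. The core.} Move from $z$ along $\sigma$ in each direction for distance $2D$, stopping earlier if an endpoint is reached. Call the resulting vertices $x$ and $y$. Join them to $\tA$ by shortest paths. These have length at most $D$, and stay at distance at least $D$ from $z$. Connecting their ends inside $\tA$, we get a path $\beta$ from $y$ to $x$ that stays at distance at least $D$ from $z$. Let $\widetilde\gamma$ be the closed path formed by $[x,y]\subset\sigma$ and $\beta$.

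Let $B\subset\hX$ be the image of $[x,y]$ and the two shortest paths, and let $\gamma$ be the image of $\widetilde\gamma$. We are in Setup~\ref{setup}, with $|B|\le12D+1$. Let $Z$ be a minimal core, and let $W\subset\tX$ be the preimage of its image in $\hX$. Lifting a null-homotopy of $\gamma$, we see that $\widetilde\gamma$ is null-homotopic in $W$.

\textbf{Step 2. An upper bound.} Let $N$ be the number of faces of $W$ all of whose vertices lie within $R$ of $z$. Suppose two distinct vertices within $R$ of $z$ had the same image in $\hX$. Then Lemma~\ref{lem:inj} would give $D\le t_A+2K_2R<D$. So the $N$ faces have distinct images in $\hX$. These images lie at distance at least $D-R\ge t_A$ from $A$. By Proposition~\ref{prop:count},
\begin{equation}\label{eq:upper}
N\le K_1(12D+1).
\end{equation}

\textbf{Step 3. A lower bound.} Define $\Phi:\tX\to\mathbb R^2$ on vertices by
\[
\Phi(p)=\bigl(d(p,x)-d(z,x),\ d(p,z)\bigr).
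\]
Extend it linearly over edges, and continuously over each face with values in the convex hull of the images of its vertices. The image of a face has area at most $L^2$.

In coordinates $(a,b)$, the path $\Phi([x,y])$ runs once along the graph of $b=|a|$, from a point with $a\le-D$ to a point with $a\ge D$. The path $\Phi(\beta)$ stays in $\{b\ge D\}$. Therefore $\Phi(\widetilde\gamma)$ has winding number $\pm1$ around every point of the triangle $\Delta=\{|a|<b<r\}$, and so $\Delta\subset\Phi(W)$. A face whose image meets $\Delta$ has a vertex within $r$ of $z$, and hence all of its vertices within $R$. The images of edges have area zero, so
\begin{equation}\label{eq:lower}
r^2=\operatorname{area}(\Delta)\le L^2N.
\end{equation}

Together, \eqref{eq:upper} and \eqref{eq:lower} give $(D/(5K_2)-L)^2\le L^2K_1(12D+1)$, which bounds $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
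We first prove hyperbolicity. Fix $M$, and consider the geodesic triangles in $\tX^1$ that have perimeter at most $M$ and corners at vertices. Let $r$ be the least integer such that in each of them, every vertex of a side is within $r$ of the union of the other two sides. It suffices to bound $r$ independently of $M$, and we may assume that $r>0$.

Choose such a triangle $abc$ and a vertex $z\in[a,b]$ at distance exactly $r$ from $[a,c]\cup[b,c]$. Move from $z$ along $[a,b]$ in each direction for distance $2r$, or until an endpoint, to get $x$ and $y$. Let $x',y'$ be nearest vertices to them in $[a,c]\cup[b,c]$. Then $d(x',y')\le6r$ and $d(z,x')\le3r$, and the geodesics $[x,x']$ and $[y,y']$ stay at distance at least $r$ from $z$.

We join $x'$ to $y'$ by a path of length at most $24r$ that also stays at distance at least $r$ from $z$. If both lie on $[a,c]$, or both on $[b,c]$, we follow that side. Otherwise, if $d(x',c)\le8r$, we follow the two sides through $c$. In the remaining case, let $p\in[x',c]$ satisfy $d(x',p)=8r$. The triangle $x'y'c$, two of whose sides lie along the original ones, has perimeter at most $M$. Since $p$ is at distance at least $2r$ from $[x',y']$, it is within $r$ of a vertex $p'\in[y',c]$. The geodesic $[p,p']$ stays at distance at least $4r$ from $z$. The path through $x',p,p',y'$ has length at most $8r+r+15r$, as required.

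We now have a path from $x$ to $y$ of length at most $26r$ that stays at distance at least $r$ from $z\in[x,y]$. Its image is a carrier in the cover $\tX$. Theorem~\ref{thm:log} gives $r\le Q\log(52r+2)$, which bounds $r$. Thus $\pi_1X$ is hyperbolic.

Finally, let $H\le\pi_1X$ be finitely generated. The corresponding cover has a finite carrier $A$. By Theorem~\ref{thm:log}, $\tA$ is quasiconvex. Since $H$ acts cocompactly on $\tA$, the subgroup $H$ is quasiconvex.
\end{proof}

\section{Angled complexes and random groups}\label{sec:examples}

It remains to verify that $\rho_+<0$ in two families. In both, $Y$ denotes an irreducible essential complex over $X$, and $\Gamma=\overline Y^1$. Then $\chi(\Gamma)=\chi(Y^1)$. Every edge of $\Gamma$ carries at least two sides of $Y$, and these lie over distinct sides of $X$.

Suppose that each corner $c$ of $X$ is given a real angle $\angle c$. For a subgraph $\Lambda$ of a link, set
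\[
\kappa(\Lambda)=2\pi-\pi\chi(\Lambda)-\sum_{c\subset\Lambda}\angle c.
\]
Following \cite{WiseSec}, $X$ has \emph{negative sectional curvature} if $\sum(\pi-\angle c)\ge2\pi$ around each face, and $\kappa(\Lambda)<0$ for each nonempty connected $\Lambda$ with all valences at least $2$. The Gauss--Bonnet computation below is standard \cite{WiseSec,WiltonSurvey}.

\begin{corollary}\label{cor:sec}
If $X$ has negative sectional curvature, then $\pi_1X$ is hyperbolic and locally quasiconvex.
\end{corollary}
\begin{proof}
Choose $\eta>0$ such that the finitely many negative numbers $\kappa(\Lambda)$ above are at most $-\eta$. The link $\Lambda_v$ of a vertex in the complex $(\Gamma,S_Y)$ embeds in a link of $X$, and has all valences at least $2$. Its curvature is at most the sum of the curvatures of its components, so $\kappa(\Lambda_v)\le-\eta$. If $X$ has $M$ corners, then $\Gamma$ has at least $\Area(Y)/M$ vertices. Summing over the corners $c$ of $Y$, we get
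\[
2\pi\bigl(\chi(\Gamma)+\Area(Y)\bigr)\le2\pi\chi(\Gamma)+\sum_c(\pi-\angle c)=\sum_v\kappa(\Lambda_v)\le-\frac\eta M\Area(Y).
\]
Hence $\rho_+(X)<0$, and Theorem~\ref{thm:main} applies.
\end{proof}

Now let $X$ be the presentation complex in Theorem~\ref{thm:random}. A \emph{reading} of a reduced word $u$ is a path in $S_X$, in either direction, that is labelled by $u$. Let $N(u)$ be the number of readings of $u$, and set $p_j=1/(2m(2m-1)^{j-1})$. We need two routine estimates.

\begin{lemma}\label{lem:words}
With probability tending to $1$, every nonempty reduced word $u$ satisfies:
\begin{enumerate}
\item $N(u)\le2k\ell\,(p_{|u|}+\ell^{-1/5})$.
\item $N(u)\le1$ if $|u|\ge\ell^{1/10}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A random reduced word is cyclically reduced with probability bounded below, so we may take the $r_i$ to be random reduced words. The letters of each then form a stationary, exponentially mixing Markov chain.

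Let $J=\lceil\frac14\log_{2m-1}\ell\rceil$. For $|u|\le J$, the number of occurrences of $u$ in $r_i$ has mean at most $\ell p_{|u|}$ and variance $O(\ell J)$. By Chebyshev's inequality, it exceeds its mean by $\ell^{4/5}/2$ with probability $O(J\ell^{-3/5})$. There are $O(\ell^{1/4})$ such words. Allowing for both directions and for readings that pass the end of a relator, with probability tending to $1$ they all satisfy
\[
N(u)\le2k\bigl(\ell p_{|u|}+\ell^{4/5}/2+J\bigr).
\]
A longer word has no more readings than its prefix of length $J$, and $\ell p_J\le\ell^{3/4}$. This proves (1).

If (2) fails, then some word of length $j=\lfloor\ell^{1/10}/3\rfloor$ has two readings, neither of which passes the end of a relator. If they have opposite directions then they do not overlap, since no nonempty reduced word is its own inverse. Expose the letters of $r_1,\dots,r_k$ in order. In all cases, each letter of the later reading is determined by letters exposed before it. So (2) fails with probability at most $(2k\ell)^2(2m-1)^{-j}$, which tends to $0$.
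\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Assume the conclusions of Lemma~\ref{lem:words}. The graph $\Gamma$ is covered by immersed circles, so it has no leaves. Call a reduced path in $\Gamma$ an \emph{arc} if its interior vertices have valence $2$. The sides over the first edge of an arc continue along all of it, and give distinct readings of its label. By (2), every arc has length less than $\ell^{1/10}$. In particular $\Gamma$ is not a circle, so it is a union of maximal arcs between vertices of valence at least $3$.

Consider an oriented maximal arc of length $j$ that ends at a vertex of valence $d$. Each strand of $S_Y$ along it continues through one of $d-1$ edges. By (1), and since $jp_{j+1}\le p_2$, the number of sides over the arc is at most
\[
j(d-1)\cdot2k\ell\,(p_{j+1}+\ell^{-1/5})\le2k\ell\,(d-1)(p_2+\ell^{-1/10}).
\]
Summing over the oriented maximal arcs counts each of the $\ell\Area(Y)$ sides twice. Writing $d_v$ for the valence of $v$, we get
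\[
\Area(Y)\le k\,(p_2+\ell^{-1/10})\sum_{d_v\ge3}d_v(d_v-1).
\]
For $3\le d\le2m$, the ratio $d(d-1)/(d-2)$ is largest at $d=2m$, where it equals $1/((2m-2)p_2)$. Also $\sum_v(d_v-2)=-2\chi(\Gamma)$. Therefore
\[
\Area(Y)\le\frac k{m-1}\Bigl(1+\frac{\ell^{-1/10}}{p_2}\Bigr)\bigl(-\chi(Y^1)\bigr).
\]
This holds for all $Y$, so $\rho_+(X)\le1-\frac{m-1}k+o(1)$. Since $k\le m-2$, the right-hand side is negative for large $\ell$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
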